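\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Proper CAT(0) actions of mapping class groups]{Mapping class groups act properly on CAT(0) spaces with bounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of every orientable surface of finite type has a metrically proper isometric action on a complete $\CAT(0)$ space. The space is an $\ell^2$-product of the Weil--Petersson completion of Teichm\"uller space and infinitely many symmetric spaces. Its tangent cones are products of lines and half-lines, and its Izeki--Nayatani invariant is $0$. On a finite-dimensional factor the action is still proper in the weaker sense of Bridson and Haefliger. In genus at least $3$, it is known that no proper action on a complete $\CAT(0)$ space is by semisimple isometries.
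\end{abstract}

\maketitle

\section{Introduction}

In \cite{KL}, Kapovich and Leeb found an obstruction to nonpositive curvature in mapping class groups: in genus at least $3$, these groups have no proper action by \emph{semisimple} isometries on a complete $\CAT(0)$ space (see also \cite[II.7.26]{BH}). Bridson \cite{Bri} showed that in these genera a Dehn twist has translation length zero in every action on such a space. He also constructed a proper action for the closed surface of genus $2$.

These results leave a basic question. Does a mapping class group act properly on \emph{any} complete $\CAT(0)$ space, if parabolic isometries are admitted? A finitely generated linear group does, by the method of Guentner, Higson and Weinberger \cite{GHW}, so a negative answer would rule out linearity. Mapping class groups act properly on finite products of quasi-trees \cite{BBF} and on injective metric spaces \cite{HHP}, but these spaces need not be $\CAT(0)$. The Weil--Petersson completion of Teichm\"uller space is $\CAT(0)$, but every Dehn twist fixes a point of it. To our knowledge, the question has been open for every closed surface of genus at least $3$.

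In another direction, Toyoda \cite{To} studied the $\CAT(0)$ spaces with ``bounded singularities'' suggested by Gromov \cite{G}. Their tangent cones are possibly infinite products of cones over a Gromov--Hausdorff precompact family. He bounded their Izeki--Nayatani invariant $\delta$, which governs the fixed-point theorems of \cite{IN}, by treating one factor at a time. His product lemma, which we use to compute $\delta$, shows that a space may be given infinitely many factors without making its singularities any worse. We add one factor for each scale at which properness has to be checked, and obtain the following answer.

\begin{theorem}\label{main}
Let $\Gamma$ be the mapping class group of a connected orientable surface of finite type. Then $\Gamma$ acts properly by isometries on a separable complete $\CAT(0)$ space $Y$ whose tangent cones are products of at most countably many lines and half-lines. In particular, $Y$ has bounded singularities and $\delta(Y)=0$.
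\end{theorem}

Here and below, \emph{proper} means metrically proper: the set
$$
\{\gamma\in\Gamma \mid d(\gamma y,y)\le R\}
$$
is finite for every $y\in Y$ and every $R$. If the surface has no boundary, we include the orientation-reversing classes in $\Gamma$. If it has boundary, the boundary is fixed pointwise. Punctures may be permuted.

The tangent cones of $Y$ embed isometrically into Hilbert space, so $Y$ is a Hilbert--Hadamard space in the sense of Gong, Wu and Yu \cite{GWY}. In general it is infinite-dimensional. For the local notion of properness, a finite-dimensional space is enough.

\begin{theorem}\label{finite}
The group $\Gamma$ acts by isometries on a finite-dimensional complete $\CAT(0)$ space so that, for every ball $B$ of radius $1$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma B\cap B\ne\emptyset$. In particular, this action is proper in the sense of \cite[I.8.2]{BH}.
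\end{theorem}

These spaces are in general not locally compact, and we do not decide whether a locally compact one exists. Theorem \ref{main} passes to subgroups, and it has the following further consequences.

\begin{corollary}\label{cor}
{\rm (i)} Let $S$ be a closed orientable surface of genus at least $2$, and let $1\to\pi_1(S)\to E\to Q\to1$ be exact. If $Q$ acts properly on a complete $\CAT(0)$ space, then so does $E$. This applies to the fundamental group of every $S$-bundle over a closed surface.

{\rm (ii)} The stable mapping class group acts properly on a complete $\CAT(0)$ space.
\end{corollary}

The proof runs as follows. By Brock's theorem \cite{Bro}, the elements that move a point of the Weil--Petersson completion by at most $R$ lie in finitely many families, each parametrized by finitely many exponents of Dehn twists (Section \ref{sec:wp}). We then use integral representations, built from tensor powers of the first homology, in which all Dehn twists are unipotent. They are polynomial on each family. Hilbert's basis theorem shows that one of them separates the elements in question, up to a finite ambiguity (Section \ref{sec:rep}).

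Representations of this kind are classical; see \cite{BL}, and \cite{KK} for the logarithms of Dehn twists in them. The use of infinitely many symmetric spaces with small weights goes back to \cite{GHW}. The new point is that the polynomial structure on Weil--Petersson bounded sets can take the place of a faithful linear representation. At the end of the paper we state the argument for an abstract group (Proposition \ref{general}).

\section{Preliminaries on products of $\CAT(0)$ spaces}

Our reference for $\CAT(0)$ spaces is \cite{BH}. All actions are isometric.

The \emph{product} of pointed metric spaces $(Y_c,o_c)$, $c=0,1,2,\dots$, is the set of sequences $(p_c)$ with $\sum_c d(p_c,o_c)^2<\infty$, with the metric
$$
d(p,q)^2=\sum_c d(p_c,q_c)^2 .
$$
A product of complete $\CAT(0)$ spaces is a complete $\CAT(0)$ space, and its geodesics are formed coordinatewise. It is separable if the factors are. We write $\varepsilon Y$ for $Y$ with its metric multiplied by $\varepsilon$.

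\begin{lemma}\label{weights}
Let a countable group $\Gamma$ act on each $Y_c$. There are numbers $\varepsilon_c>0$, with $\varepsilon_0=1$, such that $\Gamma$ acts coordinatewise on the product of the spaces $(\varepsilon_cY_c,o_c)$.
\end{lemma}

\begin{proof}
Write $\Gamma=\{\gamma_1,\gamma_2,\dots\}$. For $c\ge1$, choose $\varepsilon_c$ so that $\varepsilon_c\,d(\gamma_io_c,o_c)\le2^{-c}$ for all $i\le c$. Then $(\gamma o_c)_c$ belongs to the product for every $\gamma\in\Gamma$. By the triangle inequality, $\gamma$ preserves the product.
\end{proof}

Let $Y$ be a complete $\CAT(0)$ space and let $y\in Y$. The \emph{tangent cone} $TC_yY$ is the Euclidean cone over the completed space of directions at $y$. For $p\in Y$ and $t\in[0,1]$, let $p^t$ be the point of the geodesic $[y,p]$ at distance $t\,d(y,p)$ from $y$. Let $\log_yp\in TC_yY$ be the vector of length $d(y,p)$ in the direction of this geodesic. Then $\log_yp^t=t\log_yp$, the vectors $s\log_yp$ with $s>0$ are dense in $TC_yY$, and
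\begin{equation}\label{log}
d(\log_yp,\log_yq)=\lim_{t\to0}\frac{d(p^t,q^t)}{t}.
\end{equation}
By convexity of the metric, the quotient on the right never exceeds $d(p,q)$.

\begin{lemma}\label{tangent}
Let $Y$ be the product of complete $\CAT(0)$ spaces $(Y_c,o_c)$, and let $y=(y_c)\in Y$. Then $TC_yY$ is isometric, as a cone, to the product of the cones $TC_{y_c}Y_c$ pointed at their cone points.
\end{lemma}

\begin{proof}
By \eqref{log} and dominated convergence,
$$
d(\log_yp,\log_yq)^2=\sum_c d(\log_{y_c}p_c,\log_{y_c}q_c)^2 .
$$
Any finitely many vectors of the form $s\log_yp$ can be written with the same $s$, because $s\log_yp=s'\log_yp^{s/s'}$ for $s'\ge s$. Hence
$$
s\log_yp\longmapsto(s\log_{y_c}p_c)_c
$$
is well defined and preserves distances. It extends to an isometric embedding of $TC_yY$, whose image is complete and therefore closed. The image contains every finitely supported sequence with entries of the form $s_c\log_{y_c}p_c$, again by passing to a common $s$. These sequences are dense in the product.
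\end{proof}

\begin{definition}[\cite{IN}]
Let $\nu$ be a finitely supported probability measure on a complete $\CAT(0)$ space $Y$, other than a Dirac measure, and let $b$ be its barycenter. Consider the $1$-Lipschitz maps $\phi$ from the support of $\nu$ to a Hilbert space that satisfy $\|\phi(p)\|=d(b,p)$. Put
$$
\delta(\nu)=\inf_\phi\frac{\|\int\phi\,d\nu\|^2}{\int\|\phi\|^2\,d\nu},
\qquad
\delta(Y)=\sup_\nu\delta(\nu).
$$
For a cone $T$ with cone point $O$, let $\delta(T,O)$ be the supremum over the measures with barycenter $O$. It is $-\infty$ if there are none.
\end{definition}

We say that $Y$ has \emph{bounded singularities} if all its tangent cones are products of Euclidean cones over members of one Gromov--Hausdorff precompact family of complete $\CAT(1)$ spaces. A half-line is the cone over a point, and a line is the cone over two points at distance $\pi$. We will use the following known results.

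\begin{theorem}\label{toyoda}
{\rm (a)} {\rm(\cite{IN})} We have $\delta(Y)\le\sup_{y}\delta(TC_yY,O)$.

{\rm (b)} {\rm(\cite[Lemma 4.3]{To})} If $T$ is the product of complete $\CAT(0)$ cones $(T_c,O_c)$, then $\delta(T,O)=\sup_c\delta(T_c,O_c)$.

{\rm (c)} {\rm(\cite[Theorem 1.1]{To})} If $Y$ has bounded singularities, then $\delta(Y)<1$.
\end{theorem}

For a line or a half-line $T$, the inclusion into $\R$ shows that $\delta(T,O)\le0$. By (a) and (b), it follows that $\delta(Y)=0$ whenever the tangent cones of $Y$ are products of lines and half-lines.

Finally, let $\mathcal{P}_N=\GL(N,\R)/\mathrm{O}(N)$ with its standard invariant Riemannian metric. It is a complete $\CAT(0)$ manifold \cite[II.10]{BH}. Since $\mathrm{O}(N)$ is compact, the discrete subgroup $\GL(N,\Z)$ acts properly on $\mathcal{P}_N$.

\section{The Weil--Petersson completion and products of Dehn twists}\label{sec:wp}

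In this section and the next, $S$ is a closed orientable surface of genus $g$ with $n$ points removed, where $3g-3+n\ge1$. The group $\Gamma$ consists of the isotopy classes of all homeomorphisms of $S$. We write $T_\alpha$ for the Dehn twist about a simple closed curve $\alpha$. Basic facts on these objects can be found in \cite{FM}.

Let $\Tbar$ be the metric completion of the Teichm\"uller space of $S$ for the Weil--Petersson metric. Each pants decomposition $P$ determines a point $x_P\in\Tbar$, the noded surface in which all curves of $P$ are pinched.

The \emph{pants graph} has the isotopy classes of pants decompositions as vertices. Two of them are adjacent if one is obtained from the other by replacing a single curve $\alpha$ by a curve $\beta$ that meets $\alpha$ minimally. This means that they meet once if they fill a one-holed torus, and twice if they fill a four-holed sphere. We need three known facts.

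\begin{theorem}\label{wp}
{\rm (a)} {\rm(\cite{DW}, \cite{W1}, \cite{Y})} The space $\Tbar$ is a complete $\CAT(0)$ space on which $\Gamma$ acts by isometries.

{\rm (b)} {\rm(\cite{W2})} At a point where exactly $k$ curves are pinched, the tangent cone of $\Tbar$ is isometric to $[0,\infty)^k\times\R^{6g-6+2n-2k}$.

{\rm (c)} {\rm(\cite{Bro})} The $\Gamma$-equivariant map $P\mapsto x_P$ is a quasi-isometry from the vertex set of the pants graph to $\Tbar$.
\end{theorem}

There are finitely many $\Gamma$-orbits of pants decompositions. Fix representatives $P_1,\dots,P_q$, one from each orbit, and set
$$
o=x_{P_1},\qquad B_R=\{\gamma\in\Gamma\mid d(\gamma o,o)\le R\}.
$$
The triangle inequality gives
\begin{equation}\label{double}
B_R^{-1}B_R\subset B_{2R}.
\end{equation}
By Theorem \ref{wp}(c), there is also a constant $D$ such that
\begin{equation}\label{cobounded}
\text{every point of $\Tbar$ is within distance $D$ of a point of $\Gamma o$.}
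\end{equation}

\begin{definition}
A \emph{twist family} is a subset of $\Gamma$ of the form
$$
\{T_{\alpha_1}^{k_1}\cdots T_{\alpha_m}^{k_m}h\mid (k_1,\dots,k_m)\in\Z^m\},
$$
where $m\ge0$, the element $h\in\Gamma$ is fixed, and $\alpha_1,\dots,\alpha_m$ are fixed simple closed curves. The curves may intersect or coincide. A subset of $\Gamma$ is \emph{twist-bounded} if finitely many twist families cover it.
\end{definition}

Finite sets are twist-bounded, and so are finite unions of twist-bounded sets. Since $hT_\alpha h^{-1}=T_{h\alpha}^{\pm1}$, a product of two twist families is a twist family. Hence a product of two twist-bounded sets is twist-bounded.

\begin{lemma}\label{twistbounded}
For every $R$, the set $B_R$ is twist-bounded.
\end{lemma}

\begin{proof}
Let $G_i$ be the stabilizer of $P_i$ in $\Gamma$. The twists about the curves of $P_i$ commute. They generate a subgroup of finite index in $G_i$, because a thrice-punctured sphere has a finite mapping class group. Thus $G_i$ is twist-bounded.

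For a curve $\alpha$ of $P_i$, the curves $\beta$ that can replace $\alpha$ along an edge of the pants graph form at most two orbits under $\langle T_\alpha\rangle$. So the neighbors of $P_i$ fall into finitely many $G_i$-orbits. Consequently there is a finite set $F\subset\Gamma$, containing $1$, such that every neighbor of every $P_i$ has the form $sfP_j$ with $s\in G_i$, $f\in F$ and $1\le j\le q$. The set
$$
K=(G_1\cup\dots\cup G_q)F
$$
is twist-bounded and contains $G_1$. By induction on $r$, every vertex at distance at most $r$ from $P_1$ has the form $\kappa P_j$ with $\kappa\in K^r$.

By Theorem \ref{wp}(c), there is an integer $r$, depending on $R$, such that $\gamma P_1$ is at distance at most $r$ from $P_1$ for all $\gamma\in B_R$. Write $\gamma P_1=\kappa P_j$ with $\kappa\in K^r$. The representatives lie in distinct orbits, so $j=1$ and $\gamma\in\kappa G_1$. Hence $B_R\subset K^{r+1}$.
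\end{proof}

\section{Tensor powers and integral representations}\label{sec:rep}

Let $\pi=\pi_1(S)$, let $A=\Q\pi$ be its group algebra, and let $I\subset A$ be the augmentation ideal. Denote by $[A,A]$ the linear span of the elements $ab-ba$. For $c\ge1$, put
$$
V_c=A/(I^c+[A,A]),
$$
and let $L_c$ be the image of $\Z\pi$ in $V_c$.

Let $x_1,\dots,x_r$ generate $\pi$. Modulo $I^c$ we have $x_i^{-1}=\sum_{j<c}(1-x_i)^j$. So the abelian group $L_c$ is generated by the products of fewer than $c$ of the elements $x_i-1$, including the empty product. It is therefore free of finite rank $N_c\ge1$, and it spans $V_c$.

Every automorphism of $\pi$ preserves $I$, $[A,A]$ and $\Z\pi$. Inner automorphisms act trivially on $V_c$, since
$$
xax^{-1}-a=x(ax^{-1})-(ax^{-1})x\in[A,A]
$$
for $x\in\pi$ and $a\in A$. The natural homomorphism $\Gamma\to\mathrm{Out}(\pi)$ thus gives representations
$$
\rho_c:\Gamma\longrightarrow\GL(L_c)\cong\GL(N_c,\Z).
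$$
The equivariant surjection $V_{c+1}\to V_c$ shows that $\ker\rho_{c+1}\subset\ker\rho_c$. The aim of this section is the following statement.

\begin{proposition}\label{separate}
For every $R$ there is an integer $c=c(R)$ such that the restriction of $\rho_c$ to $B_R$ has finite fibers.
\end{proposition}

Its proof needs two lemmas.

\begin{lemma}\label{unipotent}
For every simple closed curve $\alpha$ and every $c$, the matrix $\rho_c(T_\alpha)$ is unipotent.
\end{lemma}

\begin{proof}
Let $\varphi\in\mathrm{Aut}(\pi)$ represent $T_\alpha$. On $H=I/I^2\cong H_1(S;\Q)$ it acts by $v\mapsto v\pm\langle v,\alpha\rangle\alpha$, where $\langle\cdot,\cdot\rangle$ is the algebraic intersection number. This map is unipotent, and so are its tensor powers. Multiplication gives a $\varphi$-equivariant surjection
$$
\Q\oplus H\oplus H^{\otimes2}\oplus\dots\oplus H^{\otimes(c-1)}
\longrightarrow\bigoplus_{j=0}^{c-1}I^j/I^{j+1}.
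$$
Hence $\varphi$ is unipotent on each $I^j/I^{j+1}$. It follows that $\varphi$ is unipotent on $A/I^c$, and on its quotient $V_c$.
\end{proof}

The next lemma is a form of the known fact that nilpotent quotients of $\pi$ detect mapping classes (compare \cite{BL}). We give a proof for the representations used here.

\begin{lemma}\label{kernel}
The group $\Gamma_\infty=\bigcap_c\ker\rho_c$ is finite.
\end{lemma}

\begin{proof}
The affine variety $\mathrm{Hom}(\pi,\GL(2,\mathbb{C}))$ is irreducible. If $n>0$, this holds because $\pi$ is free. If $n=0$, it is a theorem of Rapinchuk, Benyash-Krivetz and Chernousov \cite{RBC}. The ring $\mathcal{O}$ of regular functions on this variety is therefore a Noetherian domain. Let $\mathfrak{m}\subset\mathcal{O}$ be the maximal ideal of the trivial representation. Krull's intersection theorem gives $\bigcap_c\mathfrak{m}^c=0$.

The tautological representation $\pi\to\GL(2,\mathcal{O})$ extends to an algebra homomorphism $\tau:A\to M_2(\mathcal{O})$ with $\tau(I)\subset M_2(\mathfrak{m})$. As the trace vanishes on commutators,
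$$
\operatorname{tr}\tau(I^c+[A,A])\subset\mathfrak{m}^c .
$$
Let $\gamma\in\Gamma_\infty$ be represented by $\varphi\in\mathrm{Aut}(\pi)$, and let $x\in\pi$. Then $\varphi(x)-x\in I^c+[A,A]$ for all $c$, so that $\operatorname{tr}\tau(\varphi(x)-x)=0$. In other words,
\begin{equation}\label{trace}
\operatorname{tr}\sigma(\varphi(x))=\operatorname{tr}\sigma(x)
\end{equation}
for all $x\in\pi$ and all representations $\sigma:\pi\to\GL(2,\mathbb{C})$.

Fix a complete hyperbolic structure $X$ of finite area on $S$. Its holonomy lifts to a representation $\sigma:\pi\to\mathrm{SL}(2,\R)$, because either $\pi$ is free or the Euler number $\pm(2g-2)$ is even. The length $\ell$ of the closed geodesic in the class of a hyperbolic element $x$ satisfies $2\cosh(\ell/2)=|\operatorname{tr}\sigma(x)|$. By \eqref{trace}, the structures $X$ and $\gamma^{-1}X$ assign the same length to every closed curve. Lengths determine a point of Teichm\"uller space \cite[Chapter 10]{FM}, so $\gamma$ fixes $X$. Thus $\gamma$ is represented by an isometry of $X$, and there are only finitely many of these.
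\end{proof}

\begin{proof}[Proof of Proposition \ref{separate}]
Consider one twist family, and write its elements as
$$
w(k)=T_{\alpha_1}^{k_1}\cdots T_{\alpha_m}^{k_m}h,\qquad k\in\Z^m .
$$
For a unipotent $N\times N$ matrix $U$ and any integer $l$, we have
$$
U^l=\sum_{j=0}^{N-1}\binom{l}{j}(U-1)^j .
$$
By Lemma \ref{unipotent}, there is therefore a matrix $M_c$ over $\Q[z_1,\dots,z_m]$ such that
$$
\rho_c(w(k))=M_c(k)\qquad\text{for all }k\in\Z^m .
$$
Let $J_c\subset\Q[z_1,\dots,z_m]$ be the ideal generated by the entries of $M_1-1,\dots,M_c-1$. These ideals increase with $c$. By Hilbert's basis theorem, there is $c_0$ such that $J_c=J_{c_0}$ for all $c\ge c_0$.

Suppose that $w(k)\in\ker\rho_{c_0}$. The kernels are nested, so all polynomials in $J_{c_0}$ vanish at $k$. Hence $M_c(k)=1$ for every $c$, that is, $w(k)\in\Gamma_\infty$.

By Lemma \ref{twistbounded}, finitely many twist families cover $B_{2R}$. If $c$ is the largest of the corresponding numbers $c_0$, then
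$$
B_{2R}\cap\ker\rho_c\subset\Gamma_\infty .
$$
Now let $\gamma,\gamma'\in B_R$ satisfy $\rho_c(\gamma)=\rho_c(\gamma')$. By \eqref{double}, we get $\gamma^{-1}\gamma'\in\Gamma_\infty$. So each fiber lies in one coset of $\Gamma_\infty$, which is finite by Lemma \ref{kernel}.
\end{proof}

\section{Proofs of the theorems}

We first reduce both theorems to the surfaces of Section \ref{sec:wp}. For a sphere with at most three punctures, $\Gamma$ is finite, and we let it act trivially on $\R$. For the torus, $\Gamma=\GL(2,\Z)$ acts properly on $\mathcal{P}_2$. For the compact annulus, $\Gamma=\Z$ acts properly on $\R$.

For any other surface with boundary, glue a one-holed torus to each boundary component. The mapping class group injects into that of the new surface \cite[Theorem 3.18]{FM}, and both theorems pass to subgroups. So we may assume that $S$ and $\Gamma$ are as in Section \ref{sec:wp}.

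\begin{proof}[Proof of Theorem \ref{main}]
Set $(Y_0,o_0)=(\Tbar,o)$. For $c\ge1$, let $\Gamma$ act on $Y_c=\mathcal{P}_{N_c}$ through $\rho_c$, and choose a point $o_c\in Y_c$. By Lemma \ref{weights}, $\Gamma$ acts on a product
$$
Y=\Tbar\times\varepsilon_1\mathcal{P}_{N_1}\times\varepsilon_2\mathcal{P}_{N_2}\times\cdots
$$
with base point $y=(o_c)_c$. This is a separable complete $\CAT(0)$ space. By Lemma \ref{tangent} and Theorem \ref{wp}(b), its tangent cones are products of lines and half-lines. Hence it has bounded singularities, and $\delta(Y)=0$ by Theorem \ref{toyoda}.

It is enough to check properness at $y$. Fix $R$, and take $c=c(R)$ from Proposition \ref{separate}. If $d(\gamma y,y)\le R$, then the $0$-th and the $c$-th coordinates give
$$
\gamma\in B_R,\qquad d_{\mathcal{P}_{N_c}}(\rho_c(\gamma)o_c,o_c)\le R/\varepsilon_c .
$$
Since $\GL(N_c,\Z)$ acts properly on $\mathcal{P}_{N_c}$, the second condition leaves finitely many possibilities for $\rho_c(\gamma)$. Each of them has finitely many preimages in $B_R$. Thus there are only finitely many such $\gamma$.
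\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $D$ be as in \eqref{cobounded}, put $c=c(2D+2)$, and consider
$$
Y'=\Tbar\times\mathcal{P}_{N_c}.
$$
This is a complete $\CAT(0)$ space. The space $\Tbar$ is a countable union of strata, which are manifolds of bounded dimension. So $Y'$ is a countable union of compact sets of bounded dimension, and it has finite covering dimension.

Let $B$ be the ball of radius $1$ about $(x,p)\in Y'$, and choose $h\in\Gamma$ with $d(x,ho)\le D$. If $\gamma B$ meets $B$, then $\gamma$ moves each of $x$ and $p$ by at most $2$. The condition at $x$ gives $h^{-1}\gamma h\in B_{2D+2}$. The condition at $p$ leaves finitely many possibilities for $\rho_c(\gamma)$, and hence for $\rho_c(h^{-1}\gamma h)$. By Proposition \ref{separate}, only finitely many $\gamma$ remain.
\end{proof}

\begin{remark}
For a closed surface of genus at least $2$, no finite subproduct of $Y$ would suffice in Theorem \ref{main}. The Torelli group acts trivially on each $I^j/I^{j+1}$, so its image under $\rho_c$ is nilpotent. It contains a nonabelian free group, and therefore meets $\ker\rho_c$ in an infinite subgroup. Choose $f$ in this subgroup and a curve $\alpha$ with $f\alpha\ne\alpha$. The elements
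$$
T_\alpha^kT_{f\alpha}^{-k}=T_\alpha^kfT_\alpha^{-k}f^{-1},\qquad k\in\Z,
$$
are distinct and lie in $\ker\rho_c$. They also lie in a single $B_R$, since each of the two twists has a fixed point in $\Tbar$.
\end{remark}

To treat the stable mapping class group, we use products of Euclidean cones. The next lemma adapts a standard argument for the Haagerup property \cite[Proposition 6.1.1]{CCJJV}, with cones in the role of Gaussian kernels.

\begin{lemma}\label{union}
Let a countable group $G$ be an increasing union of subgroups $H_k$, each of which acts properly on a complete $\CAT(0)$ space. Then $G$ acts properly on a complete $\CAT(0)$ space.
\end{lemma}

\begin{proof}
Write $G=\{\gamma_1,\gamma_2,\dots\}$. After passing to a subsequence of the subgroups, we have $\gamma_1,\dots,\gamma_k\in H_k$. Let $H_k$ act properly on $X_k$, fix $x_k\in X_k$, and rescale $X_k$ so that
$$
d(\gamma_ix_k,x_k)\le 2^{-k}/k\qquad(i\le k).
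$$
The space $X_k$ is also $\CAT(1)$. So its Euclidean cone $C_k$ is a complete $\CAT(0)$ space \cite[II.3.14]{BH}, on which $H_k$ acts fixing the cone point $O$.

Let $W_k$ be the set of maps $f:G\to C_k$ such that $f(ah)=h^{-1}f(a)$ for all $a\in G$ and $h\in H_k$, and such that
$$
\sum_{aH_k\in G/H_k}d(f(a),O)^2<\infty .
$$
With the $\ell^2$-metric, $W_k$ is a product of copies of $C_k$. The group $G$ acts on it by $(\gamma f)(a)=f(\gamma^{-1}a)$. Let $v_k\in W_k$ be the map that equals $O$ outside $H_k$, and whose value at $1$ is the vector of length $k$ in the direction $x_k$. Then
$$
d(\gamma v_k,v_k)=
\begin{cases}
2k\sin\bigl(\tfrac12\min\{\pi,d(\gamma x_k,x_k)\}\bigr)&(\gamma\in H_k),\\
\sqrt2\,k&(\gamma\notin H_k).
\end{cases}
$$
This is at most $2^{-k}$ for $\gamma=\gamma_1,\dots,\gamma_k$, so $G$ acts on the product of the spaces $(W_k,v_k)$. For each $k$, it is at least $\sqrt2\,k$ for all but finitely many $\gamma\in G$. Hence the action on the product is proper.
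\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Conjugation and the quotient map give a homomorphism
$$
E\longrightarrow\mathrm{Aut}(\pi_1(S))\times Q .
$$
It is injective because $\pi_1(S)$ has trivial center. By the Dehn--Nielsen--Baer theorem \cite[Chapter 8]{FM}, the first factor is the mapping class group of $S$ with one point removed, orientation-reversing classes included. Take the product of the action from Theorem \ref{main} with the given action of $Q$, and restrict it to $E$.

(ii) The stable mapping class group is the increasing union of the mapping class groups of the compact orientable surfaces with one boundary component. Apply Theorem \ref{main} and Lemma \ref{union}.
\end{proof}

We close by recording what the proof of Theorem \ref{main} gives for an arbitrary group.

\begin{proposition}\label{general}
Let a countable group $\Lambda$ act on a complete $\CAT(0)$ space $Y_0$, and let $o\in Y_0$. Let $\rho_c:\Lambda\to\GL(N_c,\Z)$, $c\ge1$, be representations whose kernels have finite intersection. Assume that, for every $R$, the set $\{\gamma\in\Lambda\mid d(\gamma o,o)\le R\}$ is covered by finitely many sets
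$$
\langle u_1\rangle\cdots\langle u_m\rangle h
$$
such that $\rho_c(u_i)$ is unipotent for all $c$ and $i$. Then $\Lambda$ acts properly on a product $Y$ of $Y_0$ and countably many rescaled spaces $\mathcal{P}_N$. If $Y_0$ has bounded singularities, then so does $Y$, and $\delta(Y)<1$.
\end{proposition}

\begin{proof}
Replace $\rho_c$ by $\rho_1\oplus\dots\oplus\rho_c$, so that the kernels are nested. The hypotheses now take the place of Lemmas \ref{twistbounded}, \ref{unipotent} and \ref{kernel}. The proofs of Proposition \ref{separate} and of properness in Theorem \ref{main} used nothing else about the group.

By Lemma \ref{tangent}, every tangent cone of $Y$ is the product of a tangent cone of $Y_0$ and countably many lines. Adding the two-point space to a precompact family keeps it precompact. So $Y$ has bounded singularities if $Y_0$ does, and Theorem \ref{toyoda}(c) applies.
\end{proof}

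\end{document}
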